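\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fM}{\mathfrak M}
\newcommand{\tM}{\widetilde{\mathfrak M}^s}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\tC}{\widetilde C}
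\newcommand{\tg}{\widetilde g}
\newcommand{\oP}{\overline P}
\newcommand{\el}{\mathrm{ell}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\title{Fourier--Mukai Transforms of Very Stable and Wobbly Upward Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute mirrors for all upward flows of stable Higgs bundles of type $(1,\dots,1)$ on a curve, very stable or not. The closure of each such flow has a finite birational Cohen--Macaulay model, and the Fourier--Mukai transform defined by Arinkin's sheaf sends its structure sheaf to the direct image of a line bundle from a space of invariant flags. The corresponding product of Schur functors of the universal bundle is the transform of a Cohen--Macaulay sheaf on a union of upward flows, with the support and ranks predicted by Hausel, and these ranks are the smallest possible. The isomorphisms hold on the entire stack of Higgs bundles, in every rank and degree and every genus at least two. This extends results of Hausel--Hitchin and Fang on very stable flows.
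\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}
The ground field is $\CC$. Fix a smooth projective curve $C$ of genus $g\ge2$, with canonical bundle $K$, and a rank $r\ge 2$. The smooth fibres of the Hitchin system for $GL_r$ are self-dual, and the resulting Fourier--Mukai transform is a classical limit of the geometric Langlands correspondence \cite{DP}. According to Kapustin and Witten \cite{KW}, it should exchange complex Lagrangians with hyperholomorphic sheaves.

Hausel and Hitchin \cite{HH} tested this on the upward flows $W_\delta^+$ of $\GG_m$-fixed points of type $(1,\dots,1)$. When $W^+_\delta$ is closed, they proposed as its mirror a product $\Lambda_\delta$ of exterior powers of the universal bundle, and they verified this over a dense open subset of the Hitchin base. Fang \cite{Fa} proved it over all integral spectral curves and, if $(r,g)\neq(2,2)$, at all stable Higgs bundles with generically regular Higgs field. For flows that are not closed, Hausel \cite[\S3]{Hau1} conjectured the support and the generic ranks of the mirror of a Schur functor of the universal bundle; see \cite[\S8]{HH} for an example in rank two. More recently, Toda \cite{To} showed that over reduced spectral curves the transform intertwines elementary Hecke and Wilson operators.

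In this paper we drop the assumption that $W_\delta^+$ is closed, as well as all restrictions on $(r,g)$ and on the Higgs bundles at which the transform is evaluated.

\subsection{The Poincar\'e sheaf}
Let $\fM=\coprod_e\fM_e$ be the stack of all Higgs bundles of rank $r$, where $e=\deg E+r(r-1)(g-1)$ is the degree of the spectral sheaf. Let $h:\fM\to A$ be the Hitchin map and $\EE$ the universal bundle. Let $\tM\subset\fM$ be the open substack of stable Higgs bundles with generically regular Higgs field; it is a $\GG_m$-gerbe over its coarse space.

The Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf $\oP$ on $\tM\times_A\fM$. The construction is due to Arinkin \cite{Ar} and was carried to non-reduced curves in \cite{Li,Fa,To}; we prove the version we need in \S\ref{sec:poincare}. It defines a functor on complexes of $\GG_m$-weight $-e$:
\[
\Phi:D^b_{\mathrm{coh}}(\tM_d)_{(-e)}\longrightarrow D_{\mathrm{qcoh}}(\fM_e),\qquad \Phi(\cG)=Rp_{2*}(\oP\otimes^L p_1^*\cG).
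\]
Given a scheme $T$, a morphism $T\to\tM_d$ and a complex $\cG$ on $T$, we write $\cG(-e)$ for the derived direct image of $\cG$, placed in weight $-e$, along $T\times B\GG_m\to\tM_d$.

\subsection{Upward flows and their mirrors}\label{sec:notation}
Let $\delta=(\delta_0,\dots,\delta_{r-1})$ be divisors on $C$, with $\delta_i$ effective for $i\geq1$. Put
\[
E_\delta=\bigoplus_{i=0}^{r-1}K^{-i}(\delta_0+\dots+\delta_i),
\]
with the Higgs field given by the canonical sections of $\cO(\delta_1),\dots,\cO(\delta_{r-1})$. We call $\delta$ \emph{stable} if this Higgs bundle is stable. Its upward flow $W_\delta^+$ consists of those $(E,\phi)$ for which $(E,t\phi)$ tends to $E_\delta$ as $t\to0$. The flow is closed exactly when $\delta_1+\dots+\delta_{r-1}$ is reduced \cite[Theorem 1.2]{HH}. In that case $\delta$ is called \emph{very stable}, and otherwise \emph{wobbly}.

For $c\in C$ let $\mu_c(\delta)$ be the dominant weight of $GL_r$ whose $j$-th entry is the multiplicity of $c$ in $\delta_0+\dots+\delta_{r-j}$. Write $\epsilon\le\delta$ if $\mu_c(\delta)-\mu_c(\epsilon)$ is a sum of positive roots for every $c$. A stable $\delta$ is very stable if and only if it is minimal for this order. With $V_\mu$ the irreducible representation of highest weight $\mu$, and $V_\mu[\tau]$ its weight spaces, set
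\[
\Lambda_\delta=\bigotimes_c V_{\mu_c(\delta)}(\EE_c),\qquad
m_\delta(\epsilon)=\prod_c\dim V_{\mu_c(\delta)}[\mu_c(\epsilon)],\qquad
W_{\le\delta}=\bigcup_{\epsilon\le\delta}W_\epsilon^+ .
\]
For a divisor $B=\sum b_c\,c$ put $\Delta_B=\bigotimes_c(\det\EE_c)^{b_c}$.

We attach a second sheaf to $\delta$. Let $\Sigma$ be the support of $\delta_1+\dots+\delta_{r-1}$, let $G=GL_r^\Sigma$, and let $\fg$ be its Lie algebra. After trivializing $K_c$ for $c\in\Sigma$, restriction to $\Sigma$ gives $\ev:\fM\to[\fg/G]$. Let $\lambda=(\lambda_c)_{c\in\Sigma}$ be the dominant weight of $G$ with $\lambda_c=\mu_c(\delta)-\delta_0(c)(1,\dots,1)$, so that $\Lambda_\delta=\Delta_{\delta_0}\otimes\ev^*V_\lambda$.

Let $\Fl_\lambda$ parametrize, for each $c\in\Sigma$, a flag in $\CC^r$ with one subspace $U_{c,i}$ of dimension $i$ for each $i\ge1$ such that $\delta_i(c)>0$. It carries the ample line bundle $\cO(\lambda)=\bigotimes_{c,i}\det(\CC^r/U_{c,i})^{\delta_i(c)}$. Let $\widetilde\fg_\lambda\subset\fg\times\Fl_\lambda$ be the locus where the matrices preserve the flags, with projection $\rho:\widetilde\fg_\lambda\to\fg$. We define
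\[
\Pi_\delta=\Delta_{\delta_0}\otimes\ev^*\rho_*\cO(\lambda).
\]
For example, if $r=2$ and $\delta=(0,kc)$, then $\Lambda_\delta=\Sym^k\EE_c$, and $\Pi_\delta$ is the cokernel of the map $\Sym^{k-2}\EE_c\otimes\det\EE_c\to\Sym^k\EE_c$ given by the trace-free part of $\phi_c$.

\subsection{Main results}
In the following statements $\delta$ is any stable tuple, $E_\delta\in\fM_d$, and $e\in\mathbb Z$ is arbitrary. The first theorem gives the mirror of a single upward flow.

\begin{theorem}\label{thm:closure}
There is an integral Cohen--Macaulay variety $\widehat W_\delta$ with a morphism to $\tM_d$, which is finite onto the closure $\overline{W_\delta^+}$ and an isomorphism over $W_\delta^+$, such that
\[
\Phi\big(\cO_{\widehat W_\delta}(-e)\big)\cong\Pi_\delta\qquad\text{on all of }\fM_e .
\]
\end{theorem}

The variety $\widehat W_\delta$ is described explicitly at the end of \S\ref{sec:closure}. The second theorem gives the mirror of $\Lambda_\delta$, and confirms Hausel's prediction.

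\begin{theorem}\label{thm:schur}
The set $W_{\le\delta}$ is closed. There is a Cohen--Macaulay sheaf $\cK_\delta(-e)$ of weight $-e$ on $\tM_d$ with the following properties.
\begin{enumerate}
\item Its scheme-theoretic support is the reduced subvariety $W_{\le\delta}$, and its generic rank along $W_\epsilon^+$ is $m_\delta(\epsilon)$.
\item Its restriction to $W_\delta^+$ is $\cO_{W_\delta^+}(-e)$, the unique line bundle of weight $-e$ there.
\item $\Phi(\cK_\delta(-e))\cong\Lambda_\delta$ on all of $\fM_e$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:verystable}
If $\delta$ is very stable, then on all of $\fM_e$
\[
\Phi\big(\cO_{W_\delta^+}(-e)\big)\cong\Lambda_\delta=\Delta_{\delta_0}\otimes\bigotimes_{i=1}^{r-1}\bigotimes_{c\in\delta_i}{\textstyle\bigwedge^{r-i}}\,\EE_c .
\]
\end{corollary}

The main theorem of \cite{Fa} and its corollary follow from this by restricting to $\tM_e$ and pulling back to the $\mu_r$-gerbes used there. Our last result shows that the extra components in Theorem \ref{thm:schur}, and their multiplicities, cannot be avoided.

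\begin{theorem}\label{thm:optimal}
Let $\cG$ be a coherent sheaf of weight $-e$ on $\tM_d$, supported set-theoretically on $W_{\le\delta}$. Suppose that $\Phi(\cG)$ is a vector bundle near one point of $\fM_e$ with zero Higgs field. Then the $(\dim A)$-dimensional cycle of $\cG$ is a non-negative integer combination of the cycles of the sheaves $\cK_\epsilon(-e)$, $\epsilon\le\delta$.

In particular, if $W_\delta^+\subset\Supp\cG$, then $\cG$ has multiplicity at least $m_\delta(\epsilon)$ along each $W_\epsilon^+$. Hence some coherent sheaf with support $\overline{W_\delta^+}$ transforms to a vector bundle if and only if $\delta$ is very stable.
\end{theorem}

We do not prove that $\widehat W_\delta$ is normal, and we do not treat fixed points of other types, which lie outside $\tM$. We use that $\Phi$ is an equivalence only over integral spectral curves.

The proof of Theorem \ref{thm:schur} reads Arinkin's formula for $\oP$ as an instance of the derived McKay correspondence for $\Hilb^n(T^*C)$, and cancels it against the inverse correspondence. The sheaves on the Hilbert scheme that we use, and their Kostka multiplicities, have counterparts in the work of Gordon and Stafford \cite{GS}. The isospectral Hilbert scheme also enters \cite{To}, and Procesi bundles are proposed as mirrors of upward flows on Hilbert schemes in \cite{MZ}. For Theorem \ref{thm:closure} we let the Kirillov algebra act on these sheaves (compare \cite{Hau2}), and prove an exactness statement by passing to a curve of large genus. The Cohen--Macaulay property of $\widehat W_\delta$ is analogous to a theorem of Bezrukavnikov and Riche \cite{BR} on Steinberg varieties.

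\section{Background}

\subsection{Higgs bundles and spectral curves}
Let $\pi:S=T^*C\to C$ be the projection and $y$ the tautological section of $\pi^*K$. The Hitchin base $A=\bigoplus_{j=1}^rH^0(K^j)$ has dimension $\tg=r^2(g-1)+1$. We view $a\in A$ as a monic polynomial in $y$. It defines a curve $\tC_a\subset S$ of arithmetic genus $\tg$, and these curves form a family $\tC\to A$. A Higgs bundle corresponds to the sheaf $F=\operatorname{coker}(y-\phi)$ on $\tC_a$, and $E=\pi_*F$ \cite{BNR}. The universal such sheaf on $S\times\fM$ is flat over $\fM$ and has the resolution
\begin{equation}\label{eq:res}
0\to\pi^*(\EE\otimes K^{-1})\to\pi^*\EE\to\cF\to0 .
\end{equation}
It is invertible on the smooth locus of $\tC/A$, since $y-\phi$ has corank one there.

Counting factorizations of $a$ shows that the non-reduced curves have codimension at least $3(g-1)-1\ge2$ in $A$. Likewise, the complement of the locus $A^\el$ of integral curves has codimension at least $2(r-1)(g-1)-1$. Over $A^\el$ we have $\tM=\fM$. The coarse space of $\tM_d$ is smooth of dimension $2\tg$.

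\begin{fact}[\cite{Gi}; see {\cite[Theorem 2.1]{To}}]
The map $h:\fM\to A$ is a flat local complete intersection morphism of relative dimension $\tg-1$.
\end{fact}

\begin{fact}[{\cite[\S2 and Proposition 3.4]{HH}}]\label{fact:HH}
For stable $\delta$, the flow $W_\delta^+$ is a locally closed subvariety of the stable locus, isomorphic to $\mathbb A^{\tg}$. A semistable $(E,\phi)$ lies in it if and only if there is a filtration by subbundles $0=E_0\subset\dots\subset E_r=E$ with $\phi(E_i)\subset E_{i+1}\otimes K$ and associated graded $E_\delta$. This filtration is unique.
\end{fact}

We abbreviate Cohen--Macaulay to CM and use the following standard commutative algebra (see \cite{BH}). All schemes here are of finite type and equidimensional. The statements pass to stacks through smooth charts.

\begin{fact}\label{fact:CM}\leavevmode
\begin{enumerate}
\item A maximal CM sheaf is the direct image of its restriction to the complement of any closed subset of codimension $\ge2$.
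\item On a CM scheme, a complex of vector bundles in degrees $[-n,0]$ whose cohomology is supported in codimension $\ge n$ is a resolution of a CM sheaf of codimension $n$, possibly zero. This applies to the derived pullback of a CM sheaf of codimension $n$ on a smooth variety, whenever the preimage of its support has codimension $\ge n$.
\item Let $\cG$ be a CM sheaf on a scheme over a smooth variety $Y$. If $\Supp\cG$ has pure dimension $\dim Y+k$ and fibres of dimension $\le k$, then $\cG$ is flat over $Y$ with CM fibres. Conversely, a sheaf that is flat with CM fibres over a CM base is CM.
\end{enumerate}
\end{fact}

\subsection{The isospectral Hilbert scheme}
Write $\Hilb^n=\Hilb^n(S)$. Let $X_n$ be the reduced fibre product of $\Hilb^n$ and $S^n$ over $\Sym^nS$, with projections
\[
\Hilb^n\xleftarrow{\ \psi\ }X_n\xrightarrow{\ \sigma\ }S^n .
\]
Because $X_n$ is reduced, each of the $n$ marked points is a section of the universal subscheme over $X_n$. For the same reason, the formation of $X_n$ commutes with an \'etale map of surfaces, over the open set of subschemes which that map embeds.

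\begin{fact}[\cite{Ha1,Ha2,BKR}]\label{fact:BKR}
The variety $X_n$ is Gorenstein and $\psi$ is finite and flat of degree $n!$. The functor $R\sigma_*\psi^*:D^b(\Hilb^n)\to D^b_{\fS_n}(S^n)$ is an equivalence.
\end{fact}

Following \cite{Kr}, put $\Psi(\cG)=(\psi_*L\sigma^*\cG)^{\fS_n}$. Its right adjoint is $R\sigma_*(\omega_\psi\otimes\psi^*(-))$, where $\omega_\psi$ is the relative dualizing line bundle. This adjoint is the conjugate of $R\sigma_*\psi^*$ by Grothendieck duality, so it is an equivalence. Hence the unit of adjunction is an isomorphism:
\begin{equation}\label{eq:unit}
\cG\xrightarrow{\ \sim\ }R\sigma_*(\omega_\psi\otimes\psi^*\Psi\cG).
\end{equation}

Let $R\subset S$ be a reduced closed curve. Call $Z\in\Hilb^n$ \emph{transversal} to $R$ if it is supported on the smooth locus of $R$ and $Z\cap R$ is reduced.

\begin{lemma}\label{lem:curves}\leavevmode
\begin{enumerate}
\item The subschemes supported on $R$ form a set of dimension $\le n$. Those among them that are not transversal to $R$ form a set of dimension $\le n-1$.
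\item Let $R'\subset S\times Y$ be a locally closed family of smooth curves over a smooth base $Y$. The pullback of $X_n$ to $\Hilb^n(R'/Y)$ is the $n$-fold fibre product of $R'$ over $Y$.
\item Let $Z$ be transversal to $R$, with components of lengths $\nu_1,\dots,\nu_k$. Put $P_Z=\cO(\psi^{-1}(Z))$ and $\fS_\nu=\prod\fS_{\nu_i}$. Then
\[
P_Z\otimes_{\cO_{S^n}}\cO_{R^n}\cong\Ind_{\fS_\nu}^{\fS_n}\mathbf 1,\qquad
P_Z^*\otimes_{\cO_{S^n}}\cO_{R^n}\cong\Ind_{\fS_\nu}^{\fS_n}\mathrm{sgn}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subschemes of length $m$ supported at a given point form an irreducible variety of dimension $m-1$ \cite{Bri}. At a smooth point of $R$, transversality is a non-empty open condition on this variety. Now count dimensions.

(2) The pullback is finite, flat and generically \'etale over a smooth scheme, so it is reduced. It has the same points in $\Hilb^n(R'/Y)\times S^n$ as the fibre product, which is also a reduced closed subscheme.

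(3) Let $t$ be a local equation of $R$. The components of $Z$ have coordinate rings $\CC[t]/t^{\nu_i}$, so $Z$ lies on a smooth curve on which $t$ is a local parameter. By (2), $P_Z$ is induced from the tensor product of the coinvariant algebras $\CC[t_1,\dots,t_{\nu_i}]/(\CC[t_1,\dots,t_{\nu_i}]^{\fS_{\nu_i}}_+)$. The quotient of such an algebra by the $t_j$ is the trivial representation. The quotient of its dual by the $t_j$ is dual to its socle, which is the sign representation.
\end{proof}

\section{Poincar\'e sheaves}\label{sec:poincare}

\subsection{Abel--Jacobi maps}
Let $H_n=\Hilb^n(\tC/A)$, with projection $q:H_n\to\Hilb^n$. It is the zero scheme in $\Hilb^n\times A$ of a section of a bundle of rank $n$, and its fibres over $A$ have dimension $\le n$. So $H_n$ is CM, and it is flat and projective over $A$ of relative dimension $n$.

Let $H_n^\circ\subset H_n$ be the open set where $Z$ lies in the smooth locus of $\tC_a$. Its complement has codimension $\ge2$. Indeed, the complement is empty over smooth curves, it has positive codimension in the fibre over any reduced curve by Lemma \ref{lem:curves}(1), and non-reduced curves occur in codimension $\geq 2$.

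For a divisor $B$ on $C$ define
\[
\alpha=\alpha_{n,B}:H_n\to\fM_{n+r\deg B},\qquad (Z,a)\mapsto \mathcal Hom(I_Z,\cO_{\tC_a})\otimes\pi^*\cO(B).
\]
By duality for $\pi$, the underlying vector bundle is $(\pi_*I_Z)^\vee\otimes K^{1-r}(B)$, so this is well defined in families. Its values are generically regular.

The fibre of $\alpha$ over $(E,\phi)$ is the scheme of sections of $E(-B)$ that are cyclic for $\phi$ at the generic point of $C$. Indeed, such a section is an injection $\cO_{\tC_a}\to F\otimes\pi^*\cO(-B)$ with finite cokernel, and its dual is the inclusion of an ideal $I_Z$. Thus $\alpha$ is smooth over the locus where $H^1(E(-B))=0$. Taking $\deg B\ll0$, these smooth maps cover $\tM$. We write $H_n^s=\alpha^{-1}(\tM)$.

\subsection{Construction of the kernel}
For a line bundle $F_1$ on $\tC_a$ and any $F_2\in h^{-1}(a)$, set
\[
P(F_1,F_2)=\det R\Gamma(F_1\otimes F_2)\otimes\det R\Gamma(F_1)^{-1}\otimes\det R\Gamma(F_2)^{-1}\otimes\det R\Gamma(\cO_{\tC_a}).
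\]
This is a line bundle on an open substack of $\fM\times_A\fM$, of weight $e$ in $F_1$ when $F_2\in\fM_e$. We restrict it to stable $F_1$ and let $\oP$ be its direct image to $\tM\times_A\fM$.

For an effective Cartier divisor $D\subset\tC_a$ we have
\[
P(F_1(D),F_2)=P(F_1,F_2)\otimes\det\Gamma\big(F_2\otimes F_1(D)|_D\big)\otimes\det\Gamma\big(F_1(D)|_D\big)^{-1}.
\]
Apply this to the fibres of $\pi$ over $B$, and then to $Z$. On $H_n^\circ\times_A\fM$ we obtain
\begin{equation}\label{eq:norm}
(\alpha\times1)^*P\cong\Nm_Z(\cF)\otimes\Delta_B,
\end{equation}
where $\Nm_Z$ is the norm of a line bundle from the universal subscheme.

Following Arinkin \cite{Ar}, consider on $\Hilb^n\times\fM$ the complex
\[
Q_n=\big(\psi_*(\omega_\psi\otimes L\sigma^*\cF^{\boxtimes n})\big)^{\fS_n}.
\]

\begin{lemma}\label{lem:Q}
The complex $Q_n$ is a maximal CM sheaf on the closed substack $H_n\times_A\fM$. Its restriction to $H_n^\circ\times_A\fM$ is $\Nm_Z(\cF)$.
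\end{lemma}

\begin{proof}
By \eqref{eq:res} and the flatness of $\psi$, it is represented by vector bundles in degrees $[-n,0]$. It is supported on pairs $(Z,F)$ with $Z$ supported on the spectral curve $R$ of $F$. By Lemma \ref{lem:curves}(1) and Fact \ref{fact:CM}(2), it is a CM sheaf of codimension $n$.

Let $\mathcal I$ be the ideal of $H_n\times_A\fM$. Since $Q_n$ is pure, to show $\mathcal IQ_n=0$ it is enough to work near points $(Z,F)$ with $R$ smooth and $Z$ transversal to $R$; the other points of the support have codimension $>n$. At such a point $F\cong\cO_R$ near $Z$, so by Lemma \ref{lem:curves}(3) the fibre of $Q_n$ is $(\Ind_{\fS_\nu}^{\fS_n}\mathrm{sgn})^{\fS_n}$. This vanishes unless $Z$ is reduced. Near a reduced $Z=\{p_1,\dots,p_n\}$ the map $\psi$ is \'etale and $\psi^*Q_n=\bigotimes_j\cF_{p_j}$. This is killed by the functions $a(p_j)$, which generate $\mathcal I$. The first claim follows.

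The formation of the sheaf $Q_n$ commutes with ordinary pullback. Over $H_n^\circ$, Lemma \ref{lem:curves}(2) identifies $\psi$ with the quotient map from the $n$-th power of the smooth locus of $\tC/A$ to its symmetric power. There $\cF^{\boxtimes n}=\psi^*\Nm_Z(\cF)$ equivariantly. Since $(\psi_*\omega_\psi)^{\fS_n}=\cO$, the second claim follows.
\end{proof}

\begin{proposition}\label{prop:kernel}
The sheaf $\oP$ is coherent, maximal CM, and flat over $\tM$. For all $n$ and $B$,
\[
L(\alpha\times1)^*\oP\cong Q_n\otimes\Delta_B\qquad\text{on }H_n^s\times_A\fM .
\]
\end{proposition}

\begin{proof}
First restrict to the open set where $\alpha$ is smooth. There the isomorphism follows from flat base change, \eqref{eq:norm}, Lemma \ref{lem:Q} and Fact \ref{fact:CM}(1). These charts cover $\tM$, so $\oP$ is coherent and maximal CM. As $\tM$ is smooth, Fact \ref{fact:CM}(3) shows that $\oP$ is flat over $\tM$ with CM fibres.

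For arbitrary $n$ and $B$, the derived pullback is therefore a sheaf, flat with CM fibres over the CM scheme $H_n^s$. So it is maximal CM. It agrees with $Q_n\otimes\Delta_B$ over $H_n^\circ\cap H_n^s$, hence everywhere.
\end{proof}

By Fact \ref{fact:CM}(1), $\oP$ agrees with the kernels of \cite{Ar,MSY,Fa} wherever both are defined. In particular we may use the following result.

\begin{fact}[{\cite[Theorem C]{Ar}, \cite[Proposition 4.2]{MSY}}]\label{fact:inverse}
Over $A^\el$, the functor $\Phi$ is an equivalence onto the coherent complexes of weight $d$. Its inverse is $Rp_{1*}(\oP^\vee\otimes^Lp_2^*(-))[\tg]$, and $\oP^\vee$ is a maximal CM sheaf, flat over both factors.
\end{fact}

\subsection{A formula for the transform}
We write $\pr$ for any projection to $\fM_e$.

\begin{proposition}\label{prop:formula}
Let $\cG\in D^b_{\fS_n}(S^n)$ satisfy $q^{-1}(\Supp\Psi\cG)\subset H_n^s$. Then, functorially in $\cG$,
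\[
\Phi\big((Lq^*\Psi\cG)(-e)\big)\cong\Delta_B\otimes R\pr_*\big(\cF^{\boxtimes n}\otimes^L\cG\big)^{\fS_n}.
\]
\end{proposition}

\begin{proof}
The weights $e$ and $-e$ cancel. By flat base change, the projection formula and Proposition \ref{prop:kernel}, the left side is $\Delta_B\otimes R\pr_*(Q_n\otimes^LLq^*\Psi\cG)$, computed on $H_n\times_A\fM_e$. By the projection formula for the closed embedding into $\Hilb^n\times\fM_e$, the second factor equals
\begin{align*}
R\pr_*(Q_n\otimes^L\Psi\cG)
&=R\pr_*\big(L\sigma^*\cF^{\boxtimes n}\otimes^L\omega_\psi\otimes\psi^*\Psi\cG\big)^{\fS_n}\\
&=R\pr_*\big(\cF^{\boxtimes n}\otimes^LR\sigma_*(\omega_\psi\otimes\psi^*\Psi\cG)\big)^{\fS_n}.
\end{align*}
Now apply \eqref{eq:unit}.
\end{proof}

\section{Structure of upward flows}

From now on $\delta$ is stable, and $\Sigma$, $G$, $\lambda$ are as in \S\ref{sec:notation}. Each $\lambda_c$ is a partition. Put $n_c=|\lambda_c|$, $n=\sum n_c$ and $\alpha=\alpha_{n,\delta_0}$. The letter $\nu$ denotes a tuple of partitions $\nu_c$ of the $n_c$, and such tuples are ordered by dominance at each $c$. The tuples $\epsilon\le\delta$ correspond to the $\nu\le\lambda$ with at most $r$ parts at each point, through
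\begin{equation}\label{eq:dictionary}
\mu_c(\epsilon)=\nu_c+\delta_0(c)(1,\dots,1).
\end{equation}
Let $A^\sharp\subset A$ be the open set of curves that are unramified over $\Sigma$. It is non-empty because $K$ has no base points.

\subsection{Upward flows in the Hilbert scheme}
We say that $Z\in\Hilb^n$ has \emph{type} $\nu$ if $\pi_*\cO_Z\cong\bigoplus_{c,j}\cO_C/\mathfrak m_c^{\nu_{c,j}}$. By semicontinuity of Jordan type, having type $\le\nu$ is a closed condition. The next lemma goes back to Lazard \cite{La}.

\begin{lemma}\label{lem:lazard}
Let $O$ be a discrete valuation ring with uniformizer $x$, and let $I\subset O[y]$ be an ideal of finite colength. Let $x^{\nu_{j+1}}O$ be the ideal of coefficients of $y^j$ in elements of $I$ of degree $\le j$. Then $\nu_1\ge\nu_2\ge\cdots$ and $O[y]/I\cong\bigoplus_jO/x^{\nu_j}$ as $O$-modules.
\end{lemma}

\begin{proof}
Multiplication by $y$ gives the inequalities. Choose $f_j\in I$ of degree $j$ with leading coefficient $x^{\nu_{j+1}}$. These form an $O$-basis of $I$. We claim that $x^{\nu_{j+1}}$ divides $f_j$, which is clear for $j=0$. The element $x^{\nu_j-\nu_{j+1}}f_j-yf_{j-1}$ is a combination of $f_0,\dots,f_{j-1}$. By induction it is divisible by $x^{\nu_j}$, and so is $f_{j-1}$. This proves the claim. The monic polynomials $f_j/x^{\nu_{j+1}}$ form a basis of $O[y]$, and the lemma follows.
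\end{proof}

Let $H_\nu\subset H_n$ be the locus where $Z$ has type $\nu$, and let $H_{\le\lambda}=\bigcup_{\nu\le\lambda}H_\nu$. Since $a$ is monic of degree $r$, the set $H_\nu$ is empty if some $\nu_c$ has more than $r$ parts.

\begin{proposition}\label{prop:flows}
Every $\epsilon\le\delta$ is stable, and the flows $W_\epsilon^+$ are pairwise disjoint. If $\nu$ corresponds to $\epsilon$, then $\alpha$ maps $H_\nu$ bijectively onto $W_\epsilon^+$, and the image of $W_\epsilon^+$ in $A$ contains $A^\sharp$.

Consequently $H_{\le\lambda}\subset H_n^s$ has dimension $\tg$, the set $W_{\le\delta}$ is closed, and $\alpha:H_{\le\lambda}\to W_{\le\delta}$ is finite and bijective.
\end{proposition}

\begin{proof}
The only invariant subbundles of $E_\epsilon$ are the kernels of the powers of the Higgs field. The one of rank $j$ has degree $\sum_c(\mu_c(\epsilon)_1+\dots+\mu_c(\epsilon)_j)$ plus a constant depending only on $j$. This is at most the corresponding degree for $\delta$, with equality for $j=r$. So $\epsilon$ is stable. The Higgs bundle $E_\epsilon$ determines $\epsilon_1,\dots,\epsilon_{r-1}$, and these determine $\epsilon_0$ because $|\mu_c(\epsilon)|=|\mu_c(\delta)|$. So the flows are disjoint.

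Let $(Z,a)\in H_n$. Filter $\pi_*\cO_{\tC_a}=\bigoplus_{j<r}K^{-j}$ by the degree in $y$. The induced filtration of $\pi_*I_Z$ has graded pieces $K^{-j}(-D_{j+1})$ for effective divisors $D_1,\dots,D_r$. By Lemma \ref{lem:lazard}, $Z$ has type $\nu$ exactly when $D_j=\sum_c\nu_{c,j}\,c$ for all $j$.

Duality for $\pi$ is given by the pairing that sends two polynomials to the coefficient of $y^{r-1}$ in their product modulo $a$. The degree filtration is self-dual for this pairing. Hence its saturation in $(\pi_*I_Z)^\vee\otimes K^{1-r}\supset\pi_*\cO_{\tC_a}$ has graded pieces $K^{-i}(D_{r-i})\supset K^{-i}$. If $Z$ has type $\nu$, then after twisting by $\delta_0$ the associated graded Higgs bundle is $E_\epsilon$. Thus $\alpha(Z,a)$ is stable, by openness of stability, and it lies in $W_\epsilon^+$ by Fact \ref{fact:HH}.

Conversely, let $(E,\phi)\in W_\epsilon^+$, with its filtration. The line bundle $E_1(-\delta_0)$ has a section $s$ with divisor $\epsilon_0-\delta_0\ge0$, unique up to a scalar. The image of $\phi^is$ in $(E_{i+1}/E_i)\otimes K^i(-\delta_0)$ has divisor $\epsilon_0+\dots+\epsilon_i-\delta_0$. So $s$ is generically cyclic, and the subscheme $Z$ it defines has $D_{r-i}$ equal to this divisor; that is, $Z$ has type $\nu$. By uniqueness of the filtration, any preimage of $(E,\phi)$ in $H_\nu$ arises from $s$.

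For $a\in A^\sharp$, let $p_{c,1},\dots,p_{c,r}$ be the points of $\tC_a$ over $c$. Then $\sum\nu_{c,i}\,p_{c,i}$ has type $\nu$, so $W_\epsilon^+$ meets $h^{-1}(a)$. The last assertions hold because $H_{\le\lambda}$ is projective over $A$ and the moduli space of semistable Higgs bundles is separated.
\end{proof}

\subsection{Cohen--Macaulay sheaves on the flows}
Let $(c_1,\dots,c_n)$ list each $c\in\Sigma$ exactly $n_c$ times, and let $\Gamma=\prod\fS_{n_c}$ be its stabilizer in $\fS_n$. Put
\[
\ell=\prod_j\pi^{-1}(c_j)=\operatorname{Spec}\CC[y_1,\dots,y_n]\subset S^n,\qquad X=\sigma^{-1}(\ell),\qquad\cB=\psi_*\cO_X .
\]
By Lemma \ref{lem:curves}(1) and Fact \ref{fact:CM}(2), $X$ is CM of dimension $n$ and $L\sigma^*\cO_\ell=\cO_X$. The algebra $\CC[y_1,\dots,y_n]\rtimes\Gamma$ acts on $\cB$.

Let $\VV=\bigotimes_{j=1}^n\CC^r$, where $G$ acts on the $j$-th factor through its component at $c_j$. Choose Young idempotents $\mathsf e_\nu\in\CC[\Gamma]$, so that $\mathsf e_\nu\VV=V_\nu$, and define
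\[
\cM_\nu=\mathsf e_\nu\cB,\qquad \cK_\delta=q^*\cM_\lambda .
\]

\begin{proposition}\label{prop:M}
For $\nu\le\lambda$, the complex $Lq^*\cM_\nu=q^*\cM_\nu$ is a CM sheaf of dimension $\tg$ (or zero) supported on $H_{\le\lambda}$. There are isomorphisms
\[
\Phi\big(q^*\cM_\nu(-e)\big)\cong\Delta_{\delta_0}\otimes\mathsf e_\nu\bigotimes_j\EE_{c_j}=\Delta_{\delta_0}\otimes\ev^*V_\nu .
\]
They commute with the maps given by elements of $\mathsf e_{\nu'}(\CC[y_1,\dots,y_n]\rtimes\Gamma)\mathsf e_\nu$, where $y_j$ acts on $\EE_{c_j}$ by the Higgs field.
\end{proposition}

\begin{proof}
As a summand of $\cB$, the sheaf $\cM_\nu$ is CM of codimension $n$. By Lemma \ref{lem:curves}(1), the subschemes transversal to $\pi^{-1}(\Sigma)$ are dense in its support. At such a subscheme of type $\nu'$, the fibre of $\cM_\nu$ is $\mathsf e_\nu\Ind_{\fS_{\nu'}}^\Gamma\mathbf 1$ by Lemma \ref{lem:curves}(3). By Young's rule this vanishes unless $\nu'\le\nu$. So every point of $\Supp\cM_\nu$ has type $\le\nu$. The first claim now follows from Proposition \ref{prop:flows} and Fact \ref{fact:CM}(2).

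The equivariant sheaf $\Ind_1^{\fS_n}\cO_\ell=\bigoplus_{w\in\fS_n}w_*\cO_\ell$ carries a commuting action of $\CC[y_1,\dots,y_n]\rtimes\Gamma$, and $\Psi$ sends it to $\cB$. By \eqref{eq:res},
\[
R\pr_*\big(\cF^{\boxtimes n}\otimes^L\Ind_1^{\fS_n}\cO_\ell\big)^{\fS_n}=R\pr_*\big(\cF^{\boxtimes n}\otimes^L\cO_\ell\big)=\bigotimes_j\EE_{c_j},
\]
with $\Gamma$ permuting the factors and $y_j$ acting by the Higgs field. Apply Proposition \ref{prop:formula} to the sheaves $\mathsf e_\nu\Ind_1^{\fS_n}\cO_\ell$.
\end{proof}

\subsection{A local model}
The sheaves just constructed depend only on a jet of the spectral curve. Choose $N\ge1$ so that the universal subscheme over $X$ lies in $\pi^{-1}(N\Sigma)$. Let $J=\bigoplus_{j=1}^rH^0(K^j|_{N\Sigma})$ and $\fc=\fg/\!/G$, so that there are linear maps $A\to J\to\fc$. We write $\kappa:\fc\to\fg$ for the section by companion matrices, and also for its composite with any of the maps to $\fc$. Define the closed subscheme
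\[
T=\{(z,a)\in X\times J:\ a\text{ vanishes on }\psi(z)\},
\]
and let $\cB_J$ be the direct image of $\cO_T$ on $\Hilb^n\times J$. Its pullback to $\Hilb^n\times A$ is $q^*\cB$.

Over $A^\sharp$, we may \'etale locally label the points $p_{c,i}$ of $\tC_a$ over $\Sigma$. This identifies the centralizer of $\kappa(a)$ with the diagonal torus of $G$. Each weight $\tau$ of $\VV$ then gives a section $z_\tau=\sum\tau_{c,i}\,p_{c,i}$ of $H_n$, whose type is the dominant rearrangement of $\tau$.

Let $\mathrm{Free}_{\le\lambda}$ be the full subcategory of $G$-equivariant sheaves on $\fg$ formed by finite direct sums of the $V_\nu\otimes\cO_\fg$ with $\nu\le\lambda$.

\begin{proposition}\label{prop:functor}
There is an $\cO(\fc)$-linear functor $\cK_J$ from $\mathrm{Free}_{\le\lambda}$ to CM sheaves of codimension $2n$ on $\Hilb^n\times J$, whose pullback $\cK$ to $\Hilb^n\times A$ has the following properties.
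\begin{enumerate}
\item $\cK(V_\nu\otimes\cO_\fg)=q^*\cM_\nu$, and $\cK$ is also the derived pullback of $\cK_J$.
\item There is a natural surjection $\kappa^*\cV\to\cK(\cV)$ of sheaves on $H_n$.
\item \'Etale locally over $A^\sharp$, there is a natural isomorphism $\cK(\cV)\cong\bigoplus_\tau z_{\tau*}\big((\kappa^*\cV)[\tau]\big)$.
\item For a bounded complex $\cV^\bullet$ in $\mathrm{Free}_{\le\lambda}$ we have $\Phi(\cK(\cV^\bullet)(-e))\cong\Delta_{\delta_0}\otimes\ev^*\cV^\bullet$.
\end{enumerate}
\end{proposition}

\begin{proof}
The scheme $T$ is cut out by $n$ equations that are affine-linear in $a$. At a point of $T$ the elements $1,y,\dots,y^{r-1}$ generate $\cO_Z$ over $\cO_{N\Sigma}$, so the linear part of these equations has rank $n$. Thus $T$ is smooth over $X$ of relative dimension $\dim J-n$. Hence $\cB_J$ is CM of codimension $2n$.

The algebra $\mathsf D=\cO(\fc)[y_1,\dots,y_n]\rtimes\Gamma$ acts on $\cB_J$. It also acts on $\VV_\fg=\VV\otimes\cO_\fg$, with $y_j$ acting on the $j$-th factor by the tautological matrix. By the first fundamental theorem of invariant theory \cite{Pr}, the map
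\[
\mathsf D\longrightarrow\mathsf C:=\End_{[\fg/G]}(\VV_\fg)
\]
to the Kirillov algebra is surjective.

Now $T$ is closed in $\Hilb^n\times J\times\ell$. The marked points lie on the universal subscheme, so $a|_{c_j}(y_j)=0$ on $T$. We get a $\mathsf D$-linear surjection
\begin{equation}\label{eq:surj}
\kappa^*\VV_\fg=\bigotimes_j\cO[y_j]/\big(a|_{c_j}(y_j)\big)\longrightarrow\cB_J .
\end{equation}
So $\mathsf D$ acts on $\cB_J$ through $\mathsf C$, and we may define
\[
\cK_J(\cV)=\Hom_{[\fg/G]}(\VV_\fg,\cV)\otimes_{\mathsf C}\cB_J .
\]
This sends $V_\nu\otimes\cO_\fg=\mathsf e_\nu\VV_\fg$ to $\mathsf e_\nu\cB_J$. Its pullback $q^*\cM_\nu$ has codimension $2n$ in $\Hilb^n\times A$, so Fact \ref{fact:CM}(2) gives (1). The surjection \eqref{eq:surj} gives (2).

By Lemma \ref{lem:curves}(2), the scheme $T\times_JA^\sharp$ parametrizes tuples $(p_1,\dots,p_n)$ with $p_j\in\tC_a$ over $c_j$, and it maps such a tuple to $\sum p_j\in H_n$. So \eqref{eq:surj} identifies $\kappa^*\VV_\fg$ on $A^\sharp$ with the functions on this finite \'etale cover. The indicator function of a tuple has weight $\tau$ exactly when $\sum p_j=z_\tau$. This proves (3).

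Every morphism $\mathsf e_\nu\VV_\fg\to\mathsf e_{\nu'}\VV_\fg$ lifts to $\mathsf e_{\nu'}\mathsf D\mathsf e_\nu$, and $\Phi$ is $\cO(A)$-linear. So the isomorphisms of Proposition \ref{prop:M} are natural on $\mathrm{Free}_{\le\lambda}$. The functor $\oP\otimes p_1^*(-)$ is exact, and by the same proposition it sends each $\cK(\cV)(-e)$ to a $p_{2*}$-acyclic sheaf. Hence $\Phi$ may be computed term by term, which proves (4).
\end{proof}

\section{Proof of Main Theorems}

\subsection{Schur functors}

\begin{proof}[Proof of Theorem \ref{thm:schur} and Corollary \ref{cor:verystable}]
By Propositions \ref{prop:flows} and \ref{prop:M}, the set $W_{\le\delta}$ is closed, $\cK_\delta(-e)$ is a CM sheaf of dimension $\tg$ supported on it, and (3) holds.

The irreducible components of $W_{\le\delta}$ are the closures of the $W_\epsilon^+$, and each of them meets the preimage of $A^\sharp$. Over $A^\sharp$ we use Proposition \ref{prop:functor}(3). \'Etale locally, $\cK_\delta(-e)$ is a vector bundle of rank $\dim V_\lambda[\tau]$ on each of the disjoint sections $\alpha\circ z_\tau$. So it is generically a vector bundle of rank $m_\delta(\epsilon)>0$ on the reduced variety $W_\epsilon^+$. A CM sheaf has no embedded components, so (1) follows.

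The flow $W_\delta^+$ is open in $W_{\le\delta}$. The restriction of $\cK_\delta(-e)$ to it is a maximal CM sheaf of rank one on a smooth variety, hence a line bundle of weight $-e$. There is only one such bundle because $\operatorname{Pic}(\mathbb A^{\tg})=0$. This is (2). If $\delta$ is very stable then $W_{\le\delta}=W_\delta^+$, and the corollary follows.
\end{proof}

\subsection{Closures of upward flows}\label{sec:closure}
We will apply $\cK$ to a resolution of $\rho_*\cO(\lambda)$. The weight estimate in the next lemma is of a familiar kind; compare \cite{Bro}.

\begin{lemma}\label{lem:resolution}
We have $R\rho_*\cO(\lambda)=\rho_*\cO(\lambda)$, and this sheaf has a finite left resolution $\cV^\bullet$ by objects of $\mathrm{Free}_{\le\lambda}$.
\end{lemma}

\begin{proof}
The smooth variety $\widetilde\fg_\lambda\subset\fg\times\Fl_\lambda$ is the zero scheme of a regular section of the tangent bundle of $\Fl_\lambda$. So its canonical bundle is trivial, and relative Kodaira vanishing gives the first claim.

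Take the minimal graded equivariant free resolution of $\rho_*\cO(\lambda)$. Its terms are the cohomology groups of the derived fibre at $0\in\fg$, tensored with $\cO_\fg$. By the Koszul complex, these groups are sums of the spaces $H^j(\Fl_\lambda,\Omega^i\otimes\cO(\lambda))$. On the full flag variety, $\Omega^i\otimes\cO(\lambda)$ is filtered by line bundles of weights $\lambda-\beta$, with $\beta$ a sum of distinct positive roots. Let $\varrho$ be half the sum of the positive roots. By Bott's theorem, each highest weight that occurs has the form $\nu=w\lambda+w(\varrho-\beta)-\varrho$ with $w$ in the Weyl group. Since $\varrho-\beta$ is a weight of $V_\varrho$, we have $w(\varrho-\beta)\le\varrho$. Also $w\lambda\le\lambda$, so $\nu\le\lambda$.
\end{proof}

\begin{fact}[\cite{KL,Be}; see {\cite[\S3.7]{Ng}}]\label{fact:KL}
Let $\gamma\in\mathfrak{gl}_r(\CC[[x]])$ have separable characteristic polynomial. Consider the ind-variety of $\gamma$-stable lattices $L\subset\CC((x))^r$ equipped with a $\gamma$-stable full flag in $L/xL$. Its dimension is the colength of $\CC[[x]][\gamma]$ in its normalization.
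\end{fact}

\begin{lemma}\label{lem:parabolic}
Let $a\in A^\el$. The variety of Higgs bundles of a given degree with spectral curve $\tC_a$, equipped with $\phi$-invariant flags of type $\lambda$ over $\Sigma$, has dimension $\le\tg$.
\end{lemma}

\begin{proof}
An invariant flag can be refined to an invariant full flag. We may therefore use full flags, and enlarge $\Sigma$ so that it contains the images of the singular points of $\tC_a$. Let $f:R\to\tC_a$ be the normalization. A spectral sheaf $F$ embeds in $f_*L$, where $L=f^*F/\text{torsion}$, with cokernel of bounded length supported over $\Sigma$. So our variety is dominated by a finite type scheme of triples $(L,\ F\subset f_*L,\ \text{flags})$. Trivialize $L$ near $\Sigma$. The triples with given $L$ then inject into a product over $\Sigma$ of the spaces in Fact \ref{fact:KL}. This product has dimension $\operatorname{length}(f_*\cO_R/\cO_{\tC_a})=\tg-g(R)$, while $\dim\operatorname{Pic}(R)=g(R)$.
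\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
With $\cV^\bullet$ as in Lemma \ref{lem:resolution}, put $\cN_J=\cK_J(\cV^\bullet)$ and $\cN=\cK(\cV^\bullet)$. By Proposition \ref{prop:functor}, the complex $\cN$ is the derived pullback of $\cN_J$, it is supported on $H_{\le\lambda}$, and
\begin{equation}\label{eq:PhiN}
\Phi(\cN(-e))\cong\Delta_{\delta_0}\otimes L\ev^*\rho_*\cO(\lambda).
\end{equation}

\emph{Step 1: over $A^\el$, the complex $\cN$ is a CM sheaf of dimension $\tg$.} In this step everything is restricted to $A^\el$, and dimensions refer to coarse spaces. Let $\rho':\mathfrak P\to\fM_e$ be the base change of $\rho$ along $\ev$. It is proper, and the fibres of $\mathfrak P\to A^\el$ have dimension $\le\tg$ by Lemma \ref{lem:parabolic}. Inside the $\Fl_\lambda$-bundle over $\fM_e$, the stack $\mathfrak P$ is cut out by $\dim\Fl_\lambda$ equations. So it is a local complete intersection of the expected dimension $2\tg$, and the Koszul complex shows that the right side of \eqref{eq:PhiN} is $R\rho'_*\mathcal L$ for a line bundle $\mathcal L$. By Fact \ref{fact:inverse},
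\[
\cN(-e)\cong Rp_{1*}\big((1\times\rho')^*\oP^\vee\otimes\mathcal L\big)[\tg],\qquad p_1:\fM_d\times_A\mathfrak P\to\fM_d .
\]
The sheaf $(1\times\rho')^*\oP^\vee$ is flat over $\mathfrak P$ with CM fibres of dimension $\tg$, so it is CM of dimension $3\tg$. The fibres of $p_1$ have dimension $\le\tg$, so this sheaf is also flat over $\fM_d$ by Fact \ref{fact:CM}(3). Therefore $\cN(-e)$ is locally a complex of vector bundles in degrees $[-\tg,0]$. It is supported on $W_{\le\delta}$, which has codimension $\tg$. By Fact \ref{fact:CM}(2) it is a CM sheaf of that codimension. Since $\alpha$ is finite on $H_{\le\lambda}$, the claim follows.

\emph{Step 2: $\cN_J$ is a CM sheaf of codimension $2n$.} The complex $\cN_J$ is the direct image, under a finite map, of a complex on $T/\Gamma$. The latter depends only on the $J$-scheme $T$ with its $\Gamma$-action and its functions $y_j$. We use this to change the curve.

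Let $C'$ be a smooth plane curve of large degree, with a subset $\Sigma'$ in bijection with $\Sigma$. Choose functions on $C$ and $C'$ that are \'etale near $\Sigma$ and $\Sigma'$, induce the chosen trivializations of the cotangent spaces, and map both sets bijectively onto the same subset of $\mathbb A^1$. They induce \'etale maps to $T^*\mathbb A^1$. Since $X_n$ commutes with such maps, the schemes $X$ for $C$ and for $C'$ are identified, together with their universal subschemes. Hence so are the schemes $J$ and $T$.

It is thus enough to prove the claim for $C'$, with the same weight $\lambda$. If the degree of $C'$ is large, then the corresponding tuple $\delta'$ is stable, the linear map from the Hitchin base $A'$ to $J$ is surjective, and $A'\setminus A'^{\,\el}$ has codimension greater than $\dim J$. So $A'^{\,\el}\to J$ is smooth and surjective. The claim follows from Step 1 for $C'$ by faithful flatness.

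\emph{Step 3: the transform.} Return to $C$. The set $H_{\le\lambda}$ has codimension $2n$ in $\Hilb^n\times A$. By Step 2 and Fact \ref{fact:CM}(2), $\cN$ is a CM sheaf of dimension $\tg$ over all of $A$. Since $\oP$ is flat over $\tM$, the left side of \eqref{eq:PhiN} lies in degrees $\ge0$. The right side lies in degrees $\le0$. Hence $\Phi(\cN(-e))\cong\Pi_\delta$.

\emph{Step 4: $\cN$ is a structure sheaf.} Let $\fc_\lambda$ be the affine space of tuples of monic polynomials, one for each graded piece of the flags in $\Fl_\lambda$, with degree the rank of that piece. Multiplication is a finite map $\fc_\lambda\to\fc$, and characteristic polynomials give a $G$-invariant map $\widetilde\fg_\lambda\to\fc_\lambda$. So $\cO(\fc_\lambda)$ acts on $\rho_*\cO(\lambda)$. This action lifts to $\cV^\bullet$ uniquely up to homotopy, and so $\cO(\fc_\lambda)$ acts on $\cN$. Proposition \ref{prop:functor}(2) gives an $\cO(\fc_\lambda)$-linear surjection $\kappa^*\rho_*\cO(\lambda)\to\cN$.

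An invariant flag for a companion matrix is the same as a factorization of its characteristic polynomial. So the base change of $\widetilde\fg_\lambda$ along $\kappa:\fc\to\fg$ is $\fc_\lambda$, on which $\cO(\lambda)$ is trivial. It follows that $\cN$ is the structure sheaf of a closed subscheme
\[
\widehat W_\delta\subset H_n\times_\fc\fc_\lambda .
\]

This scheme is CM of pure dimension $\tg$ and finite over $W_{\le\delta}$. By Proposition \ref{prop:flows}, each of its components meets the preimage of $A^\sharp$. At a regular semisimple element, the weights of the fibre of $\rho_*\cO(\lambda)$ are the Weyl conjugates of $\lambda$, each occurring once. By Proposition \ref{prop:functor}(3), over $A^\sharp$ the scheme $\widehat W_\delta$ is the union of the sections $z_\tau$ for these weights $\tau$, so it maps isomorphically to $W_\delta^+$ there. Hence $\widehat W_\delta$ is integral, and it is finite and birational over $\overline{W_\delta^+}$. The map is an isomorphism over $W_\delta^+$ because $W_\delta^+$ is normal.
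\end{proof}

Explicitly, $\widehat W_\delta$ is the closure in $H_n\times_\fc\fc_\lambda$ of the following set. Take $a\in A^\sharp$ and a divisor $Z=\sum\lambda_{c,i}\,p_{c,i}$ on $\tC_a$, and factor each polynomial $a|_c$ by grouping its roots according to their multiplicity in $Z$.

\subsection{Optimality}
Let $\iota:\Bun_e\to\fM_e$ be the locus where $\phi=0$. It is the smooth connected stack of vector bundles of the corresponding degree.

\begin{lemma}\label{lem:bricks}
For $\epsilon,\epsilon'\le\delta$, the space $\Hom(\iota^*\Lambda_\epsilon,\iota^*\Lambda_{\epsilon'})$ is $\CC$ if $\epsilon=\epsilon'$, and zero otherwise.
\end{lemma}

\begin{proof}
Let $\nu,\nu'$ correspond to $\epsilon,\epsilon'$ under \eqref{eq:dictionary}. After cancelling $\Delta_{\delta_0}$, a homomorphism $f$ has fibres $f_E:V_\nu(E|_\Sigma)\to V_{\nu'}(E|_\Sigma)$. Fix $E$, a point $p\notin\Sigma$, and an automorphism $u$ of $E|_{C\setminus p}$ of determinant $1$. For large $m$, the bundles $E$ and $uE$ are subsheaves of $E(mp)$ of the same colength, with quotients supported at $p$. All such subsheaves form a connected projective variety, since it is the image of a tower of projective bundles. On this variety the $\EE_c$ with $c\in\Sigma$ are trivialized, so $f$ is constant and $f_E=f_{uE}$. Since $u:E\to uE$ is an isomorphism, $f_E$ commutes with $u|_\Sigma$.

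The bundle $E|_{C\setminus p}$ is a sum of line bundles, so products of elementary matrices realize every element of $\prod_{c\in\Sigma}SL(E_c)$ as some $u|_\Sigma$. Thus $f_E$ is equivariant for this group. Because $|\nu_c|=|\nu'_c|$ for all $c$, the irreducible representations $V_\nu$ and $V_{\nu'}$ of this group are isomorphic only if $\nu=\nu'$. By Schur's lemma, either $f=0$, or $\nu=\nu'$ and $f$ is a regular function on $\Bun_e$. Such a function is constant, since the dense semistable locus has a projective moduli space.
\end{proof}

Call a class of sheaves \emph{saturated} if it contains $0$ and, whenever it contains two terms of a short exact sequence, it contains the third.

\begin{lemma}\label{lem:devissage}
A saturated class of coherent sheaves of weight $-e$ on $\tM_d$ that contains $\cK_\epsilon(-e)$ for all $\epsilon\le\delta$ contains every such sheaf supported on $W_{\le\delta}$.
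\end{lemma}

\begin{proof}
Add the flows one at a time, in an order refining $\le$. So let $Y=Y'\sqcup W_\epsilon^+$, where $Y$ and $Y'$ are closed and $W_{\le\epsilon}\subset Y$, and assume the result for $Y'$. Let $U$ be the complement of $Y'$.

Suppose that $\cG_1$ and $\cG_2$ are supported on $Y$ and isomorphic on $U$. Extend the graph of the isomorphism to a subsheaf of $\cG_1\oplus\cG_2$. Its two projections have kernels and cokernels supported on $Y'$. So whether a sheaf supported on $Y$ belongs to the class depends only on its restriction to $U$. Coherent sheaves and subsheaves extend from $U$, so the restrictions of the members again form a saturated class.

This class contains $\cO_{W_\epsilon^+}(-e)$ by Theorem \ref{thm:schur}(2). Every coherent sheaf on an affine space has a finite free resolution, so the class contains all sheaves of weight $-e$ on the reduced variety $W_\epsilon^+$. By taking extensions, it contains all sheaves of weight $-e$ supported there.
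\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
Let $\mathcal T$ be the category of iterated extensions of the bundles $\iota^*\Lambda_\epsilon$ with $\epsilon\le\delta$. Ringel's simplification \cite[\S1.2]{Ri} applies to any objects of an abelian category whose Hom spaces are as in Lemma \ref{lem:bricks}. It says that $\mathcal T$ is closed under kernels, cokernels and extensions, and that the $\iota^*\Lambda_\epsilon$ are its simple objects.

By Theorem \ref{thm:schur}(1), the cycles of the $\cK_\epsilon(-e)$ are unitriangular with respect to the cycles $[\overline{W_\epsilon^+}]$. So the cycle of any $\cG$ supported on $W_{\le\delta}$ is a combination of them, with unique integer coefficients $k_\epsilon(\cG)$. Consider the sheaves $\cG$ for which $L\iota^*\Phi(\cG)$ is bounded with cohomology in $\mathcal T$, and whose Jordan--H\"older multiplicities satisfy
\[
k_\epsilon(\cG)=\sum_i(-1)^i\big[\mathcal H^i(L\iota^*\Phi(\cG)):\iota^*\Lambda_\epsilon\big]\qquad\text{for all }\epsilon\le\delta .
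\]
They form a saturated class, which contains the $\cK_\epsilon(-e)$ by Theorem \ref{thm:schur}(3). By Lemma \ref{lem:devissage} it contains every $\cG$.

Now suppose that $\Phi(\cG)$ is a vector bundle near one point of $\Bun_e$. The objects of $\mathcal T$ are vector bundles and $\Bun_e$ is connected, so only $\mathcal H^0$ can be non-zero. Hence all $k_\epsilon(\cG)\ge0$, which is the first assertion.

The coefficient $k_\delta(\cG)$ is the multiplicity of $\cG$ along $W_\delta^+$. If it is positive, then $\cG$ has multiplicity at least $m_\delta(\epsilon)\ge1$ along each $W_\epsilon^+$. For wobbly $\delta$ there is some $\epsilon<\delta$, so the support of $\cG$ is strictly larger than $\overline{W_\delta^+}$. For very stable $\delta$, Corollary \ref{cor:verystable} provides the required sheaf.
\end{proof}

\begin{thebibliography}{Hau2}

\bibitem[Ar]{Ar} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

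\bibitem[Be]{Be} R. Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag manifolds}, Math. Res. Lett. 3 (1996).

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989).

\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Bri]{Bri} J. Brian\c{c}on, \emph{Description de $\Hilb^n\CC\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem[Bro]{Bro} B. Broer, \emph{Line bundles on the cotangent bundle of the flag variety}, Invent. Math. 113 (1993).

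\bibitem[DP]{DP} R. Donagi and T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem[Fa]{Fa} D. Fang, \emph{On Fourier--Mukai transforms of upward flows for Hitchin systems}, arXiv:2504.04309.

\bibitem[Gi]{Gi} V. Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

\bibitem[GS]{GS} I. Gordon and J. T. Stafford, \emph{Rational Cherednik algebras and Hilbert schemes, II: representations and sheaves}, Duke Math. J. 132 (2006).

\bibitem[Ha1]{Ha1} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).

\bibitem[Ha2]{Ha2} M. Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. 149 (2002).

\bibitem[Hau1]{Hau1} T. Hausel, \emph{Enhanced mirror symmetry for Langlands dual Hitchin systems}, arXiv:2112.09455.

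\bibitem[Hau2]{Hau2} T. Hausel, \emph{Commutative avatars of representations of semisimple Lie groups}, arXiv:2311.02711.

\bibitem[HH]{HH} T. Hausel and N. Hitchin, \emph{Very stable Higgs bundles, equivariant multiplicity and mirror symmetry}, Invent. Math. 228 (2022).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).

\bibitem[Kr]{Kr} A. Krug, \emph{Remarks on the derived McKay correspondence for Hilbert schemes of points and tautological bundles}, Math. Ann. 371 (2018).

\bibitem[KW]{KW} A. Kapustin and E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).

\bibitem[La]{La} D. Lazard, \emph{Ideal bases and primary decomposition: case of two variables}, J. Symbolic Comput. 1 (1985).

\bibitem[Li]{Li} M. Li, \emph{Construction of the Poincar\'e sheaf for higher genus curves}, arXiv:1801.02993.

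\bibitem[MSY]{MSY} D. Maulik, J. Shen and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).

\bibitem[M\v Z]{MZ} A. Minets and F. \v Zivanovi\'c, \emph{Equivariant multiplicities and mirror symmetry for Hilbert schemes}, arXiv:2602.14897.

\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[Ri]{Ri} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).

\bibitem[To]{To} Y. Toda, \emph{A proof of Dolbeault geometric Langlands for $\mathrm{GL}_2$ with reduced spectral curves}, arXiv:2602.09359.

\end{thebibliography}

\end{document}
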